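\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Heisenberg ferromagnet from Hartree--Fock theory]{Derivation of the Heisenberg ferromagnet from Hartree--Fock theory in the dilute limit}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the unrestricted Hartree--Fock model of a three-dimensional hydrogen crystal, with point nuclei, electrons of spin $1/2$ and unscreened Coulomb forces. For a large lattice spacing $R$ we prove that, in samples of any size and up to a surface term, the low energy states are governed by the classical Heisenberg model with ferromagnetic coupling $\frac1{15}R^3e^{-2R}\log R$. It follows that the thermodynamic limit is given by the periodic Hartree--Fock model and that the ground state is ferromagnetic. For every choice of the period, the periodic minimizer is fully polarized and unique up to a rotation of the spin.

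\bigskip

{\it MSC 2020:} 81V70; 82D40; 35Q40
\end{abstract}

\maketitle

\section{Introduction}

A hydrogen crystal consists of protons, clamped at the points of a finite subset $\Lambda$ of a lattice $\cL\subset\R^3$, and of as many electrons. In the Hartree--Fock (HF) approximation the electrons are described by a density matrix, that is, an operator $0\le\gamma\le1$ on $L^2(\R^3;\C^2)$ with finite kinetic energy. With $w(x)=1/|x|$, the energy in atomic units is
\begin{equation}\label{HF}
\cE_\Lambda(\gamma)=\tr\Big(-\tfrac12\Delta-\sum_{i\in\Lambda}w(\cdot-i)\Big)\gamma+\tfrac12D(\rho_\gamma)-\tfrac12X(\gamma)+\tfrac12\sum_{\substack{i,j\in\Lambda\\ i\ne j}}w(i-j).
\end{equation}
Here $\rho_\gamma(x)=\tr_{\C^2}\gamma(x,x)$, $D(\rho)=D(\rho,\rho)$ and
\[
D(\rho,\rho')=\int\bar\rho\,(w*\rho'),\qquad X(\gamma)=\iint w(x-y)\,\|\gamma(x,y)\|_2^2\,dx\,dy .
\]
No symmetry is imposed on $\gamma$: the orbitals may be complex, and their spin may vary from point to point. Under the constraint $\tr\gamma=|\Lambda|$ minimizers exist and are projections \cite{LS,Li}.

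The first question about (\ref{HF}) is its thermodynamic limit. Catto, Le Bris and Lions \cite{CLL} identified this limit for the reduced model, in which $X$ is dropped and the functional is convex; see also \cite{CDL}. For the full model they introduced a periodic HF problem and proved that it has minimizers, but left open whether it describes the limit. Ghimenti and Lewin \cite{GhL} showed that these minimizers are projections solving a self-consistent equation. The general method of \cite{HLS} yields the existence of thermodynamic limits for Coulomb crystals, without identifying the state. The obstacle is that (\ref{HF}) is not convex, so its minimizers may break the symmetries of the lattice.

Once spin is included, this cannot be separated from a second question, that of magnetic order. Heisenberg \cite{He} proposed that exchange between neighbouring atoms produces an effective energy
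\begin{equation}\label{Heis}
J\,\cH(n),\qquad \cH(n)=\sum_{\text{bonds }\{i,j\}\subset\Lambda}(1-n_i\cdot n_j),
\end{equation}
for the spins $n_i$, here unit vectors, with $J>0$ in a ferromagnet. To justify this picture in a realistic quantum system is one of the problems in Simon's list \cite{Si}. With one electron per site the usual expectation is the opposite sign, and hence a doubled period \cite{Sl,An}. This is indeed what HF theory gives for the half-filled Hubbard model \cite{BLS}. Ferromagnetism has been proved in HF theory for the Hubbard model at low filling, among collinear states \cite{BLT}, and for the dilute electron gas, among translation invariant states \cite{GL}. We know of no result that determines the magnetic order of unrestricted HF ground states in a crystal of point nuclei.

We answer both questions when the lattice spacing $R$ is large. We prove that (\ref{HF}) reduces to (\ref{Heis}), with
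\begin{equation}\label{JR}
J=J_R:=\tfrac1{15}R^3e^{-2R}\log R>0,
\end{equation}
for all $R$ above a threshold that does not depend on $\Lambda$ (Theorem \ref{main}). Consequently the energy per atom converges and the ground states have ferromagnetic long-range order (Corollary \ref{cor1}). The limit is the periodic HF energy, and enlarging the period never lowers it (Corollary \ref{cor2}).

The logarithm in (\ref{JR}) is classical. It appears in Sugiura's evaluation \cite{Su} of the two-atom exchange integral of Heitler and London \cite{HL}. Our task is to show that nothing overrides it in an arbitrarily large crystal: neither the relaxation of the orbitals, nor charge transfer, nor non-collinear textures, nor the long range of the forces. Since a slow twist of the spins has an arbitrarily small energy per atom, an error proportional to the volume would be fatal, however small its coefficient. Every bulk error has to be bounded by $\cH(n)$ itself.

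Our results concern the HF model only. For the two-electron Schr\"odinger equation, correlations remove the logarithm and the coupling is antiferromagnetic \cite{Her,HF}. We therefore do not solve Simon's problem for the many-body equation. We show that Heisenberg's mechanism does operate in HF theory, with the opposite sign to the exact two-atom coupling.

Below, $C$ and $c$ are positive constants that depend only on the shape of the lattice, while $C_R$ and $O_R(\cdot)$ may also depend on $R$. None of them depends on $\Lambda$, and $R$ is always large. For a function $a$ and $j\in\cL$ we write $a_j=a(\cdot-j)$. On operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms, and $K[\gamma]$ has kernel $w(x-y)\gamma(x,y)$. For a projection $\Pi$ we put $\Pi^\perp=1-\Pi$.

Section 2 constructs a periodic, fully polarized solution of the HF equation. We use a Lyapunov--Schmidt argument in $\ell^1$-type spaces over single-well states, a technique developed for the nonlinear Schr\"odinger equation in \cite{PSM,FS}; for the linear theory see \cite{Ca}. In Section 3 we attach a spin to each localized orbital of this solution, expand the energy in overlaps in the manner of L\"owdin \cite{Lo}, and prove a global lower bound that excludes all other states.

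\section{Tight-binding results for the polarized crystal}

\begin{hypothesis}\label{hyp}
We have $\cL=R\cL_1$, where $\cL_1\subset\R^3$ is a fixed lattice whose shortest nonzero vectors have length one and generate $\cL_1$.
\end{hypothesis}

The simple, body-centred and face-centred cubic lattices are examples. A \emph{bond} is a pair of sites at distance $R$. Put $\jb j=1+|j|/R$, so that $\jb{j+k}\le\jb j\jb k$. Every $j\in\cL$ is a sum of at most $C\jb j$ shortest vectors, and $|j|>R$ implies $|j|\ge(1+c)R$. Two small parameters will occur:
\[
\tau=Re^{-R},\qquad \eps=R^2e^{-R}.
\]

Let $\Omega_k$ be the Voronoi cell of $k\in\cL$. For $s=0,2$ we use the norms
\[
\|\lambda\|_\cA=\sum_k\jb k^2|\lambda_k|,\qquad
\|a\|_{\cX^s}=\sum_k\jb k^2\|a\|_{H^s(\Omega_k)},
\]
on real sequences and on real functions in $H^s(\R^3)$, and also
\[
|\rho|_*=\sum_k\big(\|\rho\|_{L^1(\Omega_k)}+\|\rho\|_{L^\infty(\Omega_k)}\big).
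\]
The space $\cA$ is a convolution algebra. Let $G$ be the periodic solution with mean zero of $-\Delta G=4\pi(\sum_j\delta_j-|\Omega_0|^{-1})$. By scaling, $|G(x)-\mathrm{dist}(x,\cL)^{-1}|\le C/R$. The embedding $H^2(\Omega_k)\subset L^\infty(\Omega_k)$ is uniform in $R$, so
\begin{equation}\label{alg}
\begin{gathered}
\Big\|\sum_j\lambda_ja_j\Big\|_{\cX^s}\le\|\lambda\|_\cA\|a\|_{\cX^s},\qquad
\sum_j\jb j^2|a_jb|_*\le C\|a\|_{\cX^2}\|b\|_{\cX^2},\\
\|w*\rho\|_\infty+\|G*\rho\|_\infty\le C|\rho|_* .
\end{gathered}
\end{equation}
Moreover, for $2\times2$ matrices $M_k$ of norm at most one,
\begin{equation}\label{young}
\begin{gathered}
\Big\|\sum_j\lambda_ja_j\Big\|_{H^2}\le\|\lambda\|_{\ell^2}\|a\|_{\cX^2},\\
\Big\|K\Big[\sum_k|a_k\rangle\langle b_k|\otimes M_k\Big]\Big\|\le C\|a\|_{\cX^2}\|b\|_{\cX^2}.
\end{gathered}
\end{equation}
The first bound is Young's inequality. The second follows from the Hardy--Littlewood--Sobolev and Young inequalities, since $\|\psi a_k\|_{6/5}\le\sum_l\|\psi\|_{L^2(\Omega_{k+l})}\|a\|_{L^3(\Omega_l)}$.

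Let $\varphi(x)=\pi^{-1/2}e^{-|x|}$ be the hydrogen ground state, and let
\[
v=w*\varphi^2-w=-(1+|x|^{-1})e^{-2|x|}
\]
be the potential of the neutral atom. For $r=|j|\ge1$ the two-centre integrals are known in closed form \cite{HL,Su}, and give
\begin{gather}
\int\varphi\varphi_j=\Big(1+r+\frac{r^2}3\Big)e^{-r},\qquad \big(w*(\varphi\varphi_j)\big)(j)=(1+r)e^{-r},\label{two}\\
D(\varphi\varphi_j)=\tfrac2{15}r^3e^{-2r}\big(\log r+O(1)\big).\label{sug}
\end{gather}

\begin{lemma}\label{Lat}
For $j\ne0$ and $r=|j|$ we have
\begin{gather*}
w*(\varphi\varphi_j)\le Cre^{-r}(1+|x-j|),\qquad w*\varphi^2\le Cr^{-1}(1+|x-j|),\\
|v_j\varphi|\le e^{-r}(1+|x-j|^{-1})e^{-|x-j|}.
\end{gather*}
Furthermore $\sum_{j\ne0}\jb j^2|\varphi\varphi_j|_*+\sup_{j\ne0}\|\varphi\varphi_j\|_{\cX^0}\le C\eps$.
\end{lemma}

\begin{proof}
The triangle inequality gives $\varphi\varphi_j\le e^{-\max(r,|x|)}$ and the bound on $v_j\varphi$. The former, together with (\ref{two}), gives the last assertion. The first bound follows from (\ref{two}) and
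\[
|\nabla w*(\varphi\varphi_j)|\le C\|\varphi\varphi_j\|_1^{1/3}\|\varphi\varphi_j\|_\infty^{2/3}\le Cr^{2/3}e^{-r}.
\]
The second follows from $w*\varphi^2\le\min(1,|x|^{-1})$.
\end{proof}

We shall compare the crystal with a system of exactly decoupled atoms. Let $u$ be obtained from $\varphi$ by a smooth radial cutoff to $B(0,R/8)$ and normalization, so that $\|u-\varphi\|_{\cX^2}\le Ce^{-cR}$. Let $\mu$ be the uniform probability density on $B(0,R/16)$ and put $Y=w-w*\mu*\mu$. By Newton's theorem $Y$ is supported in $\overline{B(0,R/8)}$, and
\begin{equation}\label{Y}
0\le Y\le w,\qquad w-Y\le C/R,\qquad 0\le\hat Y\le\min(\hat w,CR^2).
\end{equation}
We write $D_Y,X_Y,K_Y$ when $w$ is replaced by $Y$. For $\Lambda\subset\cL$ let $\Pi_\Lambda$ be the projection onto the closed span of the $u_j$, $j\in\Lambda$, and set
\[
h_\Lambda=-\tfrac12\Delta+\tfrac12-\sum_{j\in\Lambda}Y_j,\qquad V_j=Y*u_j^2-K_Y\big[|u_j\rangle\langle u_j|\big].
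\]
On spinors, $h_\Lambda$ and $\Pi_\Lambda$ act on each component. For a unit vector $z\in\C^2$ we define $V_j^z$ like $V_j$, with $u_jz$ in place of $u_j$ in the exchange term.

\begin{lemma}\label{Ldec}
For every $\Lambda\subset\cL$ the following hold.
\begin{itemize}
\item[i.] $\|h_\Lambda\Pi_\Lambda\|\le C/R$ and $\Pi_\Lambda^\perp h_\Lambda\Pi_\Lambda^\perp\ge c\,\Pi_\Lambda^\perp(1-\Delta)\Pi_\Lambda^\perp$.
\item[ii.] $0\le V_j\le C$, $0\le V_j^z\le C$ and $V_j^z(u_jz)=0$.
\item[iii.] $\sum_j|v_j-(Y*u^2-Y)_j|\le C/R$ pointwise.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $h_\Lambda u_j$, $j\in\Lambda$, have disjoint supports, and norm $O(1/R)$ by (\ref{Y}). For the lower bound apply the IMS formula with cutoffs $\xi_j$, $j\in\Lambda$, equal to one on $B(j,R/4)$ and supported in $B(j,R/2)$. If $\Pi_\Lambda g=0$, then $\xi_jg\perp u_j$. The hydrogen gap is $3/8$ and $Y\le w$, so $\langle g,h_\Lambda g\rangle\ge\frac14\|g\|^2$. Combining this with $h_\Lambda\ge\frac14(1-\Delta)-C$ proves i.

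Property ii.\ follows from $Y\ge0$, $\hat Y\ge0$ and the Cauchy--Schwarz inequality. For iii.\ write
\[
v-(Y*u^2-Y)=w*(\varphi^2-u^2)+(w-Y)*(u^2-\delta_0).
\]
By Newton's theorem the first term is $O(e^{-cR}e^{-c|x|})$. The second is $O(1/R)$ and vanishes for $|x|\ge R/4$.
\end{proof}

\begin{lemma}\label{Llin}
Let $L=h_\cL+\sum_{j\ne0}V_j$. For every $a\in\cX^0$ there is a unique pair $(g,\lambda)\in\cX^2\times\cA$ such that
\[
Lg-\sum_j\lambda_ju_j=a,\qquad\Pi_\cL g=0,
\]
and $\|g\|_{\cX^2}+\|\lambda\|_\cA\le C\|a\|_{\cX^0}$.
\end{lemma}

\begin{proof}
By Lemma \ref{Ldec}, $L\ge c(1-\Delta)$ on the range of $\Pi_\cL^\perp$. This gives existence and uniqueness in $H^2\times\ell^2$.

Suppose that $a$ is supported in $\Omega_l$. We use the Combes--Thomas argument \cite{CT}. Given $M>0$, choose $\psi$ constant on each ball $B(j,R/3)$, with $|\nabla\psi|\le C/R$ and $|\psi-\min(|x-l|/R,M)|\le C$. Then $e^\psi$ commutes with $\Pi_\cL$ and with all the $V_j$, so
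\[
\langle e^{2\psi}g,a\rangle=\langle e^\psi g,Le^\psi g\rangle-\tfrac12\big\||\nabla\psi|e^\psi g\big\|^2\ge c\|e^\psi g\|_{H^1}^2 .
\]
Letting $M\to\infty$ we get $\|g\|_{H^1(\Omega_k)}\le Ce^{-|k-l|/R}\|a\|_2$. The same bound follows for $\lambda_k=\langle Lu_k,g\rangle-\langle u_k,a\rangle$. It then follows for $\|g\|_{H^2(\Omega_k)}$, by Hardy's inequality and elliptic regularity. Summing over $k$ and $l$ completes the proof.
\end{proof}

We now turn to the nonlinear equation. If $f$ is close to $u$ in $\cX^2$, the sequence $S=(\langle f_j,f\rangle)_j$ is close to the unit of $\cA$. Put $\tilde f=\sum_j(S^{-1})_jf_j$. Then $\langle\tilde f_j,f_k\rangle=\delta_{jk}$, and
\[
P=\sum_j|f_j\rangle\langle\tilde f_j|
\]
is the orthogonal projection onto the closed span of the $f_j$. Its density is $\rho_P=\sum_j(\tilde ff)_j$. The electrostatic potential of $\rho_P$ and of the nuclei is
\[
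W=\sum_jv_j+W',\qquad W'=G*(\tilde ff-\varphi^2).
\]
Set $H=-\frac12\Delta+\frac12+W$ and
\[
\cF(f)=(H-K[P])f=Hf-\sum_jf_j\;w*(\tilde f_jf).
\]

\begin{lemma}\label{Lsol}
There are an even function $f\in\cX^2$ with $\|f\|_2=1$ and a sequence $\lambda\in\cA$ such that
\begin{equation}\label{scf}
\cF(f)=\sum_j\lambda_jf_j,\qquad\|f-\varphi\|_{\cX^2}+\|\lambda\|_\cA\le C\tau .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{alg}), $\cF$ maps a ball of fixed radius about $u$ in $\cX^2$ into $\cX^0$, with first and second derivatives bounded uniformly in $R$.

Let $\Pi_\cL g=0$. At $f=u$ the derivative of $S$ in the direction $g$ vanishes, so that of $\tilde f$ is $g$. Since $u_ju=0$ for $j\ne0$,
\begin{align*}
\cF'(u)g={}&(H-w*u^2)g-\sum_{j\ne0}u_j\;w*(u_jg)\\
&+2u\,(G-w)*(ug)-\sum_{j\ne0}u_j\;w*(g_ju),
\end{align*}
with $H$ evaluated at $u$. The first line equals $Lg$ up to $O(R^{-1}\|g\|_{\cX^2})$ in $\cX^0$, by (\ref{Y}) and Lemma \ref{Ldec}.iii. In the second line the kernels are $O(1/R)$ on the relevant supports. Hence
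\begin{equation}\label{der}
\|\cF'(u)g-Lg\|_{\cX^0}\le CR^{-1}\|g\|_{\cX^2}.
\end{equation}

Next we estimate $\cF(\varphi)$. Expanding $S^{-1}$ gives $\tilde\varphi\varphi=\varphi^2+O(\eps^2)$ and, for $j\ne0$,
\[
\tilde\varphi_j\varphi=\varphi_j\varphi-\langle\varphi_j,\varphi\rangle\varphi^2+O(\eps^2),
\]
where the remainders are measured in the norm $\sum_j\jb j^2|\cdot|_*$. By the hydrogen equation,
\[
\cF(\varphi)=\sum_{j\ne0}\Big(v_j\varphi-\varphi_j\;w*(\varphi_j\varphi)+\langle\varphi_j,\varphi\rangle\,\varphi_j\;w*\varphi^2\Big)+O(\eps^2)
\]
in $\cX^0$. Lemma \ref{Lat} now gives $\|\cF(\varphi)\|_{\cX^0}\le C(\tau+\eps/R+\eps^2)\le C\tau$.

For $f=\varphi+g$ with $\Pi_\cL g=0$, the equation in (\ref{scf}) reads
\[
Lg-\sum_j\lambda_ju_j=-\cF(\varphi)-\big[\cF(\varphi+g)-\cF(\varphi)-Lg\big]+\sum_j\lambda_j(\varphi-u+g)_j .
\]
By (\ref{der}), the right side has Lipschitz constant $O(1/R)$ on a ball of radius $C\tau$ in the variables $(g,\lambda)$. Lemma \ref{Llin} and the contraction principle give a unique solution in this ball, and uniqueness implies that $g$ is even. Finally, $\cF$ is homogeneous of degree one and $\|\varphi+g\|_2=1+O(\tau)$, so we may normalize $f$.
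\end{proof}

From now on $f$, $P$, $W$ and $H$ refer to this solution. We put
\[
\rho_{ij}=f_if_j,\qquad t_j=\langle f_j,Hf\rangle,\qquad s_j=\langle f_j,f\rangle\ \ (j\ne0),\qquad s_0=0 .
\]

\begin{lemma}\label{Lest}
The following estimates hold.
\begin{itemize}
\item[i.] $\sum_{j\ne0}\jb j^2|\rho_{0j}|_*+\sup_{j\ne0}\|\rho_{0j}\|_{\cX^0}\le C\eps$. In particular $\|s\|_\cA\le C\eps$.
\item[ii.] $\sum_{j\ne0}\jb j^2\|f_j\;w*\rho_{0j}\|_2\le C\tau$, and $\|f_j\;w*\rho_{00}\|_2\le C/R$ for $j\ne0$.
\item[iii.] $\|W'\|_\infty+|t_0-D(\rho_{00})|+\sum_{j\ne0}\jb j^2|t_j|\le C\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{alg}) and (\ref{scf}),
\begin{equation}\label{rho}
\sum_j\jb j^2|\rho_{0j}-\varphi\varphi_j|_*+\sup_j\|\rho_{0j}-\varphi\varphi_j\|_{\cX^0}\le C\tau .
\end{equation}
Thus i., ii.\ and the bound on $W'$ follow from Lemma \ref{Lat}. Also
\[
Hf=H\varphi+O(\tau)=\varphi\;w*\varphi^2+O(\tau)=f\;w*\rho_{00}+O(\tau)\quad\text{in }\cX^0 .
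\]
So the sequence $t_j-D(\rho_{0j},\rho_{00})$ is $O(\tau)$ in $\cA$. For $j\ne0$, evenness gives $|D(\rho_{0j},\rho_{00})|=|D(\rho_{0j},\rho_{jj})|\le\|f_j\;w*\rho_{0j}\|_2$, and we apply ii.
\end{proof}

\section{Derivation of the Heisenberg model}

Let $\Lambda\subset\cL$ be finite, and let $|\partial\Lambda|$ be the number of bonds with exactly one end in $\Lambda$. A \emph{spin configuration} $n$ assigns a unit vector $n_i\in\R^3$ to each $i\in\Lambda$. Let $p_i=\frac12(1+n_i\cdot\sigma)$, where $\sigma$ is the vector of Pauli matrices, and let $z_i$ be a unit vector in the range of $p_i$. We define
\[
\gamma_n=\text{the orthogonal projection onto }\ \mathrm{span}\{f_iz_i:\ i\in\Lambda\}.
\]

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}. There is $R_0$, depending only on $\cL_1$, such that for every $R\ge R_0$ there is $e_R\in\R$ with the following properties, for all finite $\Lambda\subset\cL$.
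\begin{itemize}
\item[i.] For every spin configuration $n$,
\[
\big|\cE_\Lambda(\gamma_n)-e_R|\Lambda|-J_R\cH(n)\big|\le\frac{C}{\log R}\,J_R\cH(n)+C_R|\partial\Lambda| .
\]
\item[ii.] For every density matrix $\gamma$ with $\tr\gamma=|\Lambda|$ there is a spin configuration $n$ such that
\[
\cE_\Lambda(\gamma)\ge e_R|\Lambda|+\Big(1-\frac C{\log R}\Big)J_R\cH(n)+c\tr(\gamma_n^\perp\gamma)-C_R|\partial\Lambda| .
\]
\end{itemize}
\end{theorem}

We take $R_0$ so large that $C/\log R_0\le1/2$. The last trace counts the electrons of $\gamma$ that lie outside the model state $\gamma_n$.

The first consequence concerns finite samples. Let $\mathsf m_i=\tr(\one_{\Omega_i}\sigma\gamma)\in\R^3$ be the magnetic moment of the cell $\Omega_i$.

\begin{corollary}\label{cor1}
Let $R\ge R_0$, and let $\gamma$ minimize $\cE_\Lambda$ subject to $\tr\gamma=|\Lambda|$. Then $\big|\cE_\Lambda(\gamma)-e_R|\Lambda|\big|\le C_R|\partial\Lambda|$, and for every $k\in\cL$
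\[
\frac1{|\Lambda|}\sum_{i\in\Lambda}\Big(\big||\mathsf m_i|-1\big|+|\mathsf m_i-\mathsf m_{i+k}|\Big)\le C_R\jb k\Big(\frac{|\partial\Lambda|}{|\Lambda|}\Big)^{1/2}.
\]
\end{corollary}

\begin{remark}
As $|\partial\Lambda|/|\Lambda|\to0$, almost all cells are thus saturated and aligned with the cells at any fixed distance. We do not claim that a sample with a free surface has exactly maximal total spin, since the surface term leaves room for a very slow twist. In the periodic setting there is no surface, and the polarization is exact.
\end{remark}

Let $\Gamma\subset\cL$ be a sublattice of finite index $\nu$, with cell $\cC$, and let $\Lambda_0$ be a set of representatives of $\cL/\Gamma$. Let $G_\Gamma$ be the $\Gamma$-periodic Coulomb potential, normalized by $G_\Gamma(x)-w(x)\to0$ as $x\to0$. We call $0\le\gamma\le1$ \emph{$\Gamma$-admissible} if it commutes with the translations of $\Gamma$, has finite kinetic energy $\mathcal T(\gamma)$ in $\cC$, and satisfies $\int_\cC\rho_\gamma=\nu$. Its energy per atom $\cE^\Gamma(\gamma)$ is defined by
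\begin{align*}
\nu\,\cE^\Gamma(\gamma)={}&\mathcal T(\gamma)-\sum_{i\in\Lambda_0}\int_\cC G_\Gamma(x-i)\rho_\gamma(x)\,dx+\frac12\iint_{\cC^2}G_\Gamma(x-y)\rho_\gamma(x)\rho_\gamma(y)\,dx\,dy\\
&+\frac12\sum_{\substack{i,j\in\Lambda_0\\i\ne j}}G_\Gamma(i-j)-\frac12\int_\cC\int_{\R^3}w(x-y)\|\gamma(x,y)\|_2^2\,dy\,dx .
\end{align*}
For $\Gamma=\cL$ this is the functional of \cite{CLL,GhL} with spin, up to an additive constant. Its value does not change if $\gamma$ is regarded as periodic under a smaller sublattice.

\begin{corollary}\label{cor2}
Let $R\ge R_0$. For every $\Gamma$ and every $\Gamma$-admissible $\gamma$ we have $\cE^\Gamma(\gamma)\ge e_R$. Equality holds if and only if $\gamma=P\otimes p$ for a rank one projection $p$ on $\C^2$.
\end{corollary}

\subsection{Proof of Theorem \ref{main}}

We set $p_i=0$ and $n_i=0$ for $i\notin\Lambda$. This allows us to treat the surface as a misalignment of spins:
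\[
\cM:=\sum_{\text{bonds }\{i,j\}\subset\cL}\|p_i-p_j\|_2^2=\cH(n)+|\partial\Lambda| .
\]
For a finite sequence of sites $\omega=(\omega_0,\dots,\omega_m)$, $m\ge0$, put
\begin{gather*}
c_\omega=\prod_{l=1}^m(-s_{\omega_l-\omega_{l-1}}),\qquad p_\omega=p_{\omega_0}\cdots p_{\omega_m},\\
d(\omega)=\sum_{l=1}^m\|p_{\omega_l}-p_{\omega_{l-1}}\|_2,\qquad \ell(\omega)=\sum_{l=1}^m\jb{\omega_l-\omega_{l-1}} .
\end{gather*}
Let $T\lambda=\sum_j\lambda_jf_j$, so that $T^*T=1+s$ with $s$ acting by convolution. Let $\mathbf p=\bigoplus_ip_i$ on $\ell^2(\cL;\C^2)$. The Neumann series for the inverse Gram matrix gives
\begin{equation}\label{paths}
\gamma_n=T\sum_{m\ge0}\mathbf p(-s\mathbf p)^mT^*=\sum_\omega c_\omega|f_{\omega_0}\rangle\langle f_{\omega_m}|\otimes p_\omega .
\end{equation}
Without the factors $p_\omega$, the last series is $P$.

\begin{lemma}\label{Lpath}
We have $\|p_\omega-p_{\omega_0}\|_2\le d(\omega)$, $\|p_\omega-p_{\omega_m}\|_2\le d(\omega)$, and
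\[
|\tr p_\omega-\tr p_{\omega_0}|\le d(\omega)^2,\qquad\sum_{k\in\cL}d(\omega+k)^2\le C\ell(\omega)^2\cM .
\]
\end{lemma}

\begin{proof}
Write $p_l$ for $p_{\omega_l}$. Then $p_0\cdots p_l-p_0\cdots p_{l-1}=p_0\cdots p_{l-1}(p_l-p_{l-1})$. Summing over $l$ gives the first bound, and the second is symmetric. The trace of this difference is
\[
-\tr\big[p_0\cdots p_{l-1}(1-p_l)\,(1-p_l)p_0\big],
\]
of modulus at most $\|p_{l-1}-p_l\|_2\|p_l-p_0\|_2$. This gives the third bound. For the last one, split each step into shortest vectors and use Minkowski's inequality.
\end{proof}

We next isolate the long-range part of the energy. Let $\chi\in C_c^\infty$ be even, with $\chi\ge0$ and $\sum_j\chi_j=1$, and set
\[
\kappa=v+\chi W',\qquad\varrho=\varphi^2-\frac1{4\pi}\Delta(\chi W').
\]
Then $w*\varrho-w=\kappa$, $\sum_j\kappa_j=W$ and $\sum_j\varrho_j=\rho_P$. With $W_\Lambda=\sum_{i\in\Lambda}\kappa_i$ and $\rho_\Lambda=\sum_{i\in\Lambda}\varrho_i$, completing the square gives
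\begin{equation}\label{split}
\cE_\Lambda(\gamma)=\tr\big(-\tfrac12\Delta+W_\Lambda\big)\gamma-\tfrac12X(\gamma)+\tfrac12D(\rho_\gamma-\rho_\Lambda)+c_\Lambda
\end{equation}
for every $\gamma$, where $c_\Lambda=\frac12\sum_{i\ne j}w(i-j)-\frac12D(\rho_\Lambda)$.

The quantity $D(\varrho,\varrho_j)-w(j)=\int\varrho_j\kappa+\kappa(j)$ decays exponentially in $j$. At most $C\jb j|\partial\Lambda|$ sites $i\in\Lambda$ satisfy $i+j\notin\Lambda$. Hence $c_\Lambda=c_0|\Lambda|+O_R(|\partial\Lambda|)$ for a constant $c_0$. The sequence $(\|\kappa_kf\|_2)_k$ belongs to $\cA$, so the same counting gives
\begin{equation}\label{surf}
\sum_{i\in\Lambda}\Big(\|(W-W_\Lambda)f_i\|_2+\|(W-W_\Lambda)f_i\|_2^2\Big)\le C_R|\partial\Lambda| .
\end{equation}
We define $e_R$ as $c_0$ plus the value per cell of $\tr(-\frac12\Delta+W)P-\frac12X(P)$.

\begin{lemma}\label{Lcoul}
The charge $\eta=\rho_{\gamma_n}-\rho_\Lambda$ satisfies $D(\eta)\le CR^2\eps^4\cM+C_R|\partial\Lambda|$.
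\end{lemma}

\begin{proof}
Put $\delta_\omega=\tr p_\omega-\tr p_{\omega_0}$. By (\ref{paths}), $\eta=\eta_1+\eta_2$ with
\[
\eta_1=\sum_\omega c_\omega\delta_\omega\,\rho_{\omega_0\omega_m},\qquad\eta_2=\sum_{i\in\Lambda}(\tilde ff-\varrho)_i .
\]

We first note that if $\beta\in\cX^0$ and $\int\beta=0$, then
\begin{equation}\label{dip}
D\Big(\sum_k\lambda_k\beta_k\Big)^{1/2}\le CR\,\|\beta\|_{\cX^0}\|\lambda\|_{\ell^2}.
\end{equation}
Indeed, let $\phi\in C_c^\infty$ have average $\bar\phi^k$ on $\Omega_k$. Then
\[
\Big|\int\beta_k\phi\Big|\le\sum_l\|\beta\|_{L^2(\Omega_l)}\|\phi-\bar\phi^k\|_{L^2(\Omega_{k+l})}.
\]
By Poincar\'e's inequality the last factor has $\ell^2$ norm in $k$ at most $CR\jb l\|\nabla\phi\|_2$. So (\ref{dip}) follows by duality.

The series in (\ref{paths}) inverts $\mathbf p(1+s)\mathbf p$ on the range of $\mathbf p$. Taking the trace of a diagonal block of this identity, we find
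\[
\sum_{\omega:\,\omega_0=i}c_\omega\langle f_{\omega_m},f_i\rangle\tr p_\omega=\tr p_i .
\]
The same sum without $\tr p_\omega$ equals one. In $\eta_1$ we may therefore replace $\rho_{\omega_0\omega_m}$ by the neutral charge $\rho_{\omega_0\omega_m}-\langle f_{\omega_m},f_{\omega_0}\rangle\rho_{\omega_0\omega_0}$. For $\omega_0=0$ this charge vanishes if $\omega_m=0$, and is $O(\eps)$ in $\cX^0$ otherwise. Apply (\ref{dip}) to the translates of each $\omega$, using $|\delta_\omega|\le2d(\omega)$ and Lemma \ref{Lpath}. This gives
\[
D(\eta_1)^{1/2}\le CR\eps\sum_{\omega:\,\omega_0=0}|c_\omega|\,\ell(\omega)\,\cM^{1/2}\le CR\eps^2\cM^{1/2}.
\]

For $\eta_2$, the function $\beta=\tilde ff-\varrho\in\cX^0$ is even and $\sum_k\beta_k=0$. Hence $|\hat\beta(\xi)|\le C_R|\xi|^2$. By Parseval's identity, with $b$ running over the dual lattice,
\[
\sum_b|\hat\beta(\xi+b)|^2=C_R\Big\|\sum_k(e^{-i\xi\cdot k}-1)\beta(\cdot+k)\Big\|^2_{L^2(\Omega_0)}\le C_R|\xi|^2 .
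\]
Folding the Fourier integral for $D$ into the Brillouin zone $\mathcal B$, we obtain
\[
D(\eta_2)\le C_R\int_{\mathcal B}|\xi|^2\Big|\sum_{k\in\Lambda}e^{i\xi\cdot k}\Big|^2d\xi\le C_R|\partial\Lambda| .
\]
The last step uses $|\xi|^2\le C_R\sum_{|j|=R}|e^{i\xi\cdot j}-1|^2$ on $\mathcal B$, and Parseval's identity again.
\end{proof}

\begin{lemma}\label{Len}
We have $\cE_\Lambda(\gamma_n)=e_R|\Lambda|+\big(J_R+O(R^3e^{-2R})\big)\cM+O_R(|\partial\Lambda|)$.
\end{lemma}

\begin{proof}
By (\ref{surf}), $\tr(W-W_\Lambda)\gamma_n=O_R(|\partial\Lambda|)$. In view of (\ref{split}) and Lemma \ref{Lcoul}, it remains to evaluate $\tr H\gamma_n-\frac12X(\gamma_n)$. From (\ref{paths}),
\begin{align*}
\tr H\gamma_n&=\sum_\omega c_\omega\,t_{\omega_m-\omega_0}\tr p_\omega,\\
X(\gamma_n)&=\sum_{\omega,\omega'}c_\omega c_{\omega'}\,D(\rho_{\omega_0\omega'_{m'}},\rho_{\omega_m\omega'_0})\tr(p_\omega p_{\omega'}).
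\end{align*}
If every trace is replaced by $\tr p_{\omega_0}$, the sums become $|\Lambda|$ times the corresponding quantities per cell for $P$. These make up the term $e_R|\Lambda|$. We must estimate the effect of the replacement.

Each term is a closed loop whose links are factors $s$, $t$ or $\rho$. Call its \emph{order} the number of links that join distinct sites. Loops of order zero are unchanged, and there are none of order one. Recall that $|D(\rho,\rho')|\le C|\rho|_*|\rho'|_*$. By Lemmata \ref{Lest} and \ref{Lpath}, the loops of order $k$ contribute at most $k^C(C\eps)^k\cM$. The orders $k\ge3$ thus give $O(\eps^3\cM)$.

A loop of order two visits exactly two sites $i\ne j$, and its trace is $\tr p_ip_j$. Write $s=s_{j-i}$ and $t=t_{j-i}$. In $\tr H\gamma_n$, the paths with one and two steps give the coefficient $-2st+2s^2t_0$. In $X(\gamma_n)$, the four cases $\{m,m'\}=\{0,0\},\{0,1\},\{0,2\},\{1,1\}$ give respectively
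\[
2D(\rho_{ij}),\qquad-8sD(\rho_{ij},\rho_{jj}),\qquad4s^2D(\rho_{00}),\qquad2s^2D(\rho_{ii},\rho_{jj}).
\]
Here we used the symmetry between $i$ and $j$, which holds because $f$ is even. The total coefficient of $\tr p_ip_j$ is therefore $-I_{j-i}$, where
\[
I_j=D(\rho_{0j})-4s_jD(\rho_{0j},\rho_{jj})+2s_jt_j+2s_j^2\big(D(\rho_{00})-t_0\big)+s_j^2D(\rho_{00},\rho_{jj}).
\]
Since $\tr p_ip_j-\frac12(\tr p_i+\tr p_j)=-\frac12\|p_i-p_j\|_2^2$, the contribution of order two is
\begin{equation}\label{ord2}
\frac12\sum_{\{i,j\}}I_{j-i}\,\|p_i-p_j\|_2^2 .
\end{equation}
By Lemma \ref{Lest} and (\ref{rho}),
\[
\sum_{j\ne0}\jb j^2\big|I_j-D(\varphi\varphi_j)\big|\le C\Big(\eps\tau+\frac{\eps^2}R\Big)\le CR^3e^{-2R}.
\]
By (\ref{sug}), $D(\varphi\varphi_j)=2J_R+O(R^3e^{-2R})$ for $|j|=R$, while $\sum_{|j|>R}\jb j^2D(\varphi\varphi_j)\le e^{-2R}$. Lemma \ref{Lpath} then shows that (\ref{ord2}) equals $(J_R+O(R^3e^{-2R}))\cM$.
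\end{proof}

The next lemma says that $\gamma_n$ solves the HF equation up to an error controlled by the misalignment. Let
\[
F_n=-\tfrac12\Delta+\tfrac12+W_\Lambda-K[\gamma_n].
\]

\begin{lemma}\label{Lres}
We have $\|\gamma_n^\perp F_n\gamma_n\|_2^2\le C\tau^2\cM+C_R|\partial\Lambda|$.
\end{lemma}

\begin{proof}
The Gram matrix of the $f_iz_i$ is $1+O(\eps)$. It therefore suffices to bound $\sum_{i\in\Lambda}\|\gamma_n^\perp F_n(f_iz_i)\|^2$. By (\ref{scf}) and (\ref{paths}),
\[
F_n(f_iz_i)=\sum_j\lambda_{j-i}f_jz_i+\sum_\omega c_\omega f_{\omega_0}\,(w*\rho_{\omega_mi})\,(1-p_\omega)z_i+(W_\Lambda-W)f_iz_i .
\]
The last term is covered by (\ref{surf}).

Since $f_jp_jz_i$ lies in the range of $\gamma_n$, we may replace $z_i$ in the first sum by $(1-p_j)z_i$, of norm at most $\|p_i-p_j\|_2$. By Lemma \ref{Lpath} and Minkowski's inequality, this sum has $\ell^2$ norm in $i$ at most $C\|\lambda\|_\cA\cM^{1/2}$.

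In the second sum $\|(1-p_\omega)z_i\|\le d(\omega,i)$, where $(\omega,i)$ is the sequence $\omega$ followed by $i$. The term $\omega=(i)$ vanishes. By Lemma \ref{Lest}.ii, the terms $\omega=(j)$ and $\omega=(j,i)$ with $j\ne i$ contribute $C\tau\cM^{1/2}$ and $C\eps R^{-1}\cM^{1/2}$. All other terms have at least two links between distinct sites, and contribute $C\eps^2\cM^{1/2}$.
\end{proof}

We come to the global step. Let $\gamma$ be any density matrix with $\tr\gamma=|\Lambda|$. Choose $n$ to minimize $\|\gamma-\gamma_n\|_2$, and put
\[
Q=\gamma-\gamma_n,\qquad A=\gamma_n^\perp\gamma\gamma_n^\perp,\qquad B=\gamma_n(1-\gamma)\gamma_n,\qquad q=\tr\Theta A,
\]
where $\Theta=1-\Delta$. Then $\tr A=\tr B$. As observed in \cite{BBHS}, $\gamma^2\le\gamma$ implies $Q^2\le A+B$. Since $\Theta\gamma_n$ is bounded, Hardy's inequality gives
\begin{equation}\label{Qq}
\tr\Theta B+\|\Theta^{1/2}Q\|_2^2+X(Q)\le Cq .
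\end{equation}

\begin{lemma}\label{Lcoer}
There are $\alpha,c>0$, independent of $R$, $\Lambda$ and $\gamma$, such that
\begin{equation}\label{coer}
\tr F_n(A-B)+\tfrac{1-\alpha}2D(\rho_Q)-\tfrac12X(Q)\ge cq .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\alpha\le1/4$. Below, $o(1)$ tends to zero as $R\to\infty$ at fixed $\alpha$, uniformly in $\Lambda$ and $\gamma$.

\smallskip
{\it Step 1. Passage to decoupled atoms.} Let $\gamma_n^0=\sum_i|u_i\rangle\langle u_i|\otimes p_i$ and $E_n=\gamma_n-\gamma_n^0$. By (\ref{young}) and the operator series in (\ref{paths}),
\begin{equation}\label{En}
\|\Theta E_n\|\le Ce^{-cR},\qquad\|E_n-E_{n'}\|_2\le Ce^{-cR}\|\gamma^0_n-\gamma^0_{n'}\|_2 .
\end{equation}
For the second bound, note that $\|\gamma^0_n-\gamma^0_{n'}\|_2=\|\mathbf p-\mathbf p'\|_2$. The operator
\[
U=\big(1+E_n(2\gamma_n^0-1)\big)(1-E_n^2)^{-1/2}
\]
is unitary and $U\gamma_n^0U^*=\gamma_n$; see \cite[\S I.4.6, \S I.6.8]{Ka}. Both $U-1$ and $U^*-1=-(U-1)U^*$ are $E_n$ times a bounded operator. Hence
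\[
\|\Theta(U-1)\|+\|\Theta(U^*-1)\|\le Ce^{-cR}.
\]

Let $\gamma'=U^*\gamma U$, and define $Q',A',B'$ in the same way. Then $\tr\Theta A'=(1+o(1))q$, and (\ref{Qq}) also holds for the primed operators. From
\[
Q-Q'=(U-1)Q'U^*+Q'(U^*-1)
\]
we get $\|\Theta^{1/2}(Q-Q')\|_2\le Ce^{-cR}q^{1/2}$. Together with (\ref{Y}), this gives
\begin{equation}\label{XY}
X(Q)=X_Y(Q')+o(1)q .
\end{equation}
For a multiplication operator $\phi$ we have $\|\phi\Theta^{-1}\|_2\le C\|\phi\|_{L^2}$. The same identity therefore gives $|\tr\phi(Q-Q')|\le Ce^{-cR}\|\phi\|_{L^2}q^{1/2}$, that is, $\|\rho_Q-\rho_{Q'}\|_{L^2}\le Ce^{-cR}q^{1/2}$. By (\ref{Y}),
\begin{equation}\label{DY}
(1-\alpha)D(\rho_Q)\ge(1-\alpha)D_Y(\rho_Q)\ge(1-2\alpha)D_Y(\rho_{Q'})-o(1)q .
\end{equation}

Let $V=\sum_{i\in\Lambda}V_i^{z_i}$. Then $\|F_n-h_\Lambda-V\|\le C/R$. For the potential this follows from Lemmata \ref{Ldec}.iii and \ref{Lest}.iii, and for the exchange term from (\ref{young}), (\ref{Y}) and (\ref{paths}). By Lemma \ref{Ldec}, $V\gamma_n^0=0$ and $\|h_\Lambda\gamma_n^0\|\le C/R$. Since also $\pm h_\Lambda\le C\Theta$,
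\begin{equation}\label{FY}
\tr F_n(A-B)=\tr h_\Lambda A'+\tr VA'+o(1)q .
\end{equation}

\smallskip
{\it Step 2. Positivity of the repulsion.} Set
\[
\cI=\frac12\iint Y(x-y)\Big(\rho_{\gamma'}(x)\rho_{\gamma'}(y)-\|\gamma'(x,y)\|_2^2\Big)dx\,dy .
\]
The integrand is nonnegative. The same expression vanishes for $\gamma_n^0$, because distinct $u_i$ are out of range of $Y$. Expanding about $\gamma_n^0$ and using $V\gamma_n^0=0$, we get the exact identity
\[
\cI=\tr VA'+\tfrac12D_Y(\rho_{Q'})-\tfrac12X_Y(Q').
\]
Write $\Pi=\Pi_\Lambda$ and $q_1=\tr\Theta\,\Pi^\perp\gamma'\Pi^\perp$. Since $\gamma_n^0\le\Pi$, we have $\Pi^\perp A'\Pi^\perp=\Pi^\perp\gamma'\Pi^\perp$. Lemma \ref{Ldec}.i then gives $\tr h_\Lambda A'\ge cq_1-o(1)q$. We combine this with (\ref{XY})--(\ref{FY}), $V\ge0$ and $X_Y(Q')\le Cq$. The left side of (\ref{coer}) is then at least
\begin{equation}\label{low}
cq_1+\tfrac12\cI-\big(C\alpha+o(1)\big)q .
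\end{equation}
Also $q\le C(q_1+\tr A)$, because $\Theta\Pi$ is bounded. It now suffices to prove
\begin{equation}\label{goal}
\tr A\le C(q_1+\cI).
\end{equation}
Indeed, (\ref{coer}) then follows from (\ref{low}) by fixing $\alpha$ small and taking $R$ large.

\smallskip
{\it Step 3. The choice of the spins.} For $i\in\Lambda$ let $M_i$ be the compression of $\gamma'$ to $u_i\otimes\C^2$, with eigenvalues $1\ge a_i^+\ge a_i^-\ge0$. Let $n'$ be a configuration such that $p'_i$ projects on a top eigenvector of $M_i$. With $Z=\gamma_{n'}^0-\gamma_n^0$ we have
\[
U\gamma^0_{n'}U^*-\gamma_{n'}=(UZU^*-Z)-(E_{n'}-E_n).
\]
By (\ref{En}), the Hilbert--Schmidt norm of this operator is at most
\[
Ce^{-cR}\|Z\|_2\le Ce^{-cR}\big(\|Q\|_2+\|\gamma'-\gamma^0_{n'}\|_2\big).
\]
The minimality of $n$ gives $\|Q\|_2\le\|\gamma-\gamma_{n'}\|_2$, and hence $\|Q\|_2\le2\|\gamma'-\gamma_{n'}^0\|_2$. Now
\[
\|Q\|_2^2+\tr(\gamma-\gamma^2)=2\tr A,\qquad\|\gamma'-\gamma^0_{n'}\|_2^2+\tr(\gamma-\gamma^2)=2\sum_i(1-a_i^+).
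\]
Therefore $\tr A\le4\sum_i(1-a_i^+)$.

The trace constraint reads $\sum_i(1-a_i^+-a_i^-)=\tr\Pi^\perp\gamma'\le q_1$. Distinguishing the cases $a_i^-\le1/2$ and $a_i^->1/2$, we see that
\[
1-a_i^+\le2(1-a_i^+)(1-a_i^-)+2a_i^+a_i^-=2(1-a_i^+-a_i^-)+4\det M_i .
\]
Consequently
\begin{equation}\label{det}
\tr A\le8q_1+16\sum_i\det M_i .
\end{equation}

\smallskip
{\it Step 4. Double occupancy.} Let $b_i$ be the indicator function of $B(i,1)$, and put $\hat u_i=b_iu_i/\|b_iu_i\|$ and $g=\sqrt{\gamma'}$. Since $Y(x)\ge1/4$ for $|x|\le2$,
\[
\cI\ge\frac18\sum_{i\in\Lambda}\Big[(\tr b_i\gamma'b_i)^2-\tr(b_i\gamma'b_i)^2\Big]\ge\frac14\sum_{i\in\Lambda}\big\|g(\hat u_i\!\uparrow)\wedge g(\hat u_i\!\downarrow)\big\|^2,
\]
where $\|a\wedge b\|^2$ denotes the Gram determinant. Likewise $\det M_i=\|g(u_i\!\uparrow)\wedge g(u_i\!\downarrow)\|^2$.

Write $\hat u_i=\beta u_i+y_i$ with $y_i\perp u_i$ and $c\le\beta\le1$. The $y_i$ have disjoint supports and norm at most one, and $\Pi y_i=0$. Since $\|g\|\le1$,
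\[
\beta^2\sqrt{\det M_i}\le\big\|g(\hat u_i\!\uparrow)\wedge g(\hat u_i\!\downarrow)\big\|+\|g(y_i\!\uparrow)\|+\|g(y_i\!\downarrow)\| .
\]
Squaring and summing gives $\sum_i\det M_i\le C(\cI+\tr\Pi^\perp\gamma')$. With (\ref{det}), this proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part i.\ is Lemma \ref{Len}. For part ii., choose $n$ as above. By (\ref{split}) and $\tr Q=0$,
\[
\cE_\Lambda(\gamma)-\cE_\Lambda(\gamma_n)=\tr F_nQ+D(\eta,\rho_Q)+\tfrac12D(\rho_Q)-\tfrac12X(Q).
\]
We have $D(\eta,\rho_Q)\ge-\frac\alpha2D(\rho_Q)-\frac1{2\alpha}D(\eta)$. Since $\|\gamma_n^\perp Q\gamma_n\|_2^2\le\tr A\le q$, we also have
\[
\tr F_nQ\ge\tr F_n(A-B)-2\|\gamma_n^\perp F_n\gamma_n\|_2\,q^{1/2}.
\]
Lemmata \ref{Lcoul}, \ref{Lres} and \ref{Lcoer} then yield
\[
\cE_\Lambda(\gamma)\ge\cE_\Lambda(\gamma_n)+\tfrac c2q-C(\tau^2+R^2\eps^4)\cM-C_R|\partial\Lambda| .
\]
The coefficient of $\cM$ is $O(R^2e^{-2R})$, which is smaller than $J_R/\log R$. Since $q\ge\tr(\gamma_n^\perp\gamma)$, part i.\ completes the proof.
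\end{proof}

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

Both proofs use the fact that $\gamma_n$ is locally close to a polarized periodic state:
\begin{equation}\label{loc}
\sum_{i\in\cL}\big\|\one_{\Omega_i}(\gamma_n-P\otimes p_i)\big\|_1^2\le C\cM .
\end{equation}
Indeed, by (\ref{paths}) the norm on the left is at most $C\sum_\omega|c_\omega|\,\|f_{\omega_0}\|_{L^2(\Omega_i)}\,d(i,\omega)$. Lemma \ref{Lpath} and Minkowski's inequality give (\ref{loc}).

\begin{proof}[Proof of Corollary \ref{cor1}]
A constant configuration in Theorem \ref{main}.i gives the upper bound on the energy. Part ii.\ gives the lower bound, together with a configuration $n$ for which $\cM+\tr A\le C_R|\partial\Lambda|$. The off-diagonal blocks of $Q$ have rank at most $|\Lambda|$, so
\[
\|Q\|_1\le2\tr A+2(|\Lambda|\tr A)^{1/2}\le C_R(|\Lambda|\,|\partial\Lambda|)^{1/2}.
\]
The moment of $P\otimes p_i$ in $\Omega_i$ is $n_i$. By (\ref{loc}), the sum of $|\mathsf m_i-n_i|$ over $\Lambda\cup(\Lambda+k)$ is therefore at most $C_R(|\Lambda|\,|\partial\Lambda|)^{1/2}$. Lemma \ref{Lpath} gives $\sum_i|n_i-n_{i+k}|^2\le C\jb k^2\cM$, and the claim follows from the Cauchy--Schwarz inequality.
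\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
In this proof the constants may depend on $R$, $\Gamma$ and $\gamma$. Choose a real $\theta\in C_c^\infty$ with $\sum_{k\in\Gamma}\theta_k^2=1$. The charge $\zeta=\theta^2\rho_\gamma-\sum_{i\in\Lambda_0}\delta_i$ is neutral. If $\theta$ is translated by $y\in\R^3$, the dipole moment of $\zeta$ is $\nu y$ plus a bounded continuous function of $y$. By Brouwer's theorem we may thus assume that this moment vanishes.

Let $\Gamma_L$ be a parallelepiped of $L^3$ points of $\Gamma$, and put
\[
\Lambda=\Lambda_0+\Gamma_L,\qquad\theta^L=\Big(\sum_{k\in\Gamma_L}\theta_k^2\Big)^{1/2},\qquad\gamma^L=\theta^L\gamma\,\theta^L .
\]
Then $\gamma^L$ is a density matrix of trace $|\Lambda|$, and $|\partial\Lambda|=O(L^2)$. We claim that
\begin{equation}\label{lim}
\lim_{L\to\infty}|\Lambda|^{-1}\cE_\Lambda(\gamma^L)=\cE^\Gamma(\gamma).
\end{equation}
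The function $\theta^L$ has bounded gradient, and takes only the values $0$ and $1$ outside a boundary layer. So the kinetic and exchange energies per atom converge, the latter by dominated convergence.

The electrostatic energy is $\frac12\sum_{k,l\in\Gamma_L}D(\zeta_k,\zeta_l)$, with the self-energies of the nuclei omitted. As $\zeta$ has neither charge nor dipole moment, the function $x\mapsto D(\zeta,\zeta(\cdot-x))$ is $O(|x|^{-5})$ at infinity. Its integral is zero, because its Fourier transform $4\pi|\hat\zeta(\xi)|^2/|\xi|^2$ vanishes at the origin. Its periodization is therefore the function obtained by replacing $w$ with $G_\Gamma$: both solve the same Poisson equation and have mean zero. The normalization of $G_\Gamma$ makes the omitted self-energies agree. This proves (\ref{lim}), and Theorem \ref{main}.ii gives $\cE^\Gamma(\gamma)\ge e_R$.

Suppose that equality holds. Theorem \ref{main}.ii then provides configurations $n$ with $\cM+\|\gamma^L-\gamma_n\|_2^2=o(L^3)$. Since $\one_{\Omega_i}\gamma$ is Hilbert--Schmidt, we also have $\sum_{i\in\Lambda}\|\one_{\Omega_i}(\gamma^L-\gamma)\|_2^2=o(L^3)$. Fix $i_0\in\Lambda_0$. By (\ref{loc}) and Lemma \ref{Lpath},
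\[
\sum_{k\in\Gamma_L}\ \sum_{i\in\Lambda_0}\big\|\one_{\Omega_{i+k}}(\gamma-P\otimes p_{i_0+k})\big\|_2^2=o(L^3).
\]
By periodicity, each inner sum is at least $\min_p\sum_{i\in\Lambda_0}\|\one_{\Omega_i}(\gamma-P\otimes p)\|_2^2$, the minimum being over rank one projections. This minimum is therefore zero, and $\gamma=P\otimes p$.

Conversely, let $\gamma=P\otimes p$. We may take $\Gamma=\cL$, $\Lambda_0=\{0\}$ and $\theta$ even. Then $\rho_{\gamma^L}-\rho_\Lambda=\sum_{i\in\Lambda}\beta_i$, where $\beta=\theta^2\rho_P-\varrho$ is even and $\sum_{k\in\cL}\beta_k=0$. The estimate of $\eta_2$ in Lemma \ref{Lcoul} gives $D(\rho_{\gamma^L}-\rho_\Lambda)=O(L^2)$. By (\ref{split}) and the definition of $e_R$, the limit in (\ref{lim}) equals $e_R$.
\end{proof}

\end{document}
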